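\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amssymb,mathrsfs,enumitem}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=4pt}

\def\cC{\mathscr{C}}\def\cL{\mathscr{L}}\def\cM{\mathscr{M}}
\def\cO{\mathscr{O}}\def\cP{\mathscr{P}}\def\cS{\mathscr{S}}
\def\cU{\mathscr{U}}\def\cV{\mathscr{V}}\def\cW{\mathscr{W}}
\def\BC{\mathbb{C}}\def\BN{\mathbb{N}}\def\BP{\mathbb{P}}\def\BZ{\mathbb{Z}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\SI}{SI}
\DeclareMathOperator{\VSI}{VSI}\DeclareMathOperator{\SD}{SD}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\md}{mod}\DeclareMathOperator{\RG}{R\Gamma}

\numberwithin{equation}{section}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
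\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Setup}[Lemma]{Setup}
\newtheorem{Remark}[Lemma]{Remark}
\newtheorem{ThmIntro}{Theorem}
\renewcommand{\theThmIntro}{\Alph{ThmIntro}}

\begin{document}
\setlength{\parindent}{0pt}
\setlength{\parskip}{7pt}

\title[Orthogonal collections and strange duality]{Reciprocity for directed orthogonal collections and strange duality on the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $v$ and $w$ be orthogonal classes in the Grothendieck group of $\BP^2$. Each gives a line bundle on the moduli space of semistable sheaves of the other, and Le Potier's strange duality conjecture predicts that the two spaces of sections are dual. For classes of positive rank and positive height, we prove that {\em for each $w$, the conjecture holds for all but finitely many $v$}. There is no bound on either rank. We also treat $w$ of rank zero.

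\medskip
\noindent
The proof takes place in the extension closure of a directed orthogonal collection, which is the module category of a quiver with relations. We show that in any such category, the determinant is a perfect pairing between semi-invariants of modules and semi-invariants of projective presentations. This extends Derksen--Weyman reciprocity beyond the hereditary case.

\medskip
\noindent
The finitely many remaining classes $v$ are not settled here.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $v,w$ be classes in $K_0(\BP^2)$ with $\chi(v\otimes w)=0$, and let $\cM(v)$, $\cM(w)$ be the stacks of Gieseker semistable sheaves of these classes. Under a mild condition on slopes, the pairs $(E,F)$ with $H^0(E\otimes F)\neq0$ are the zeros of a section of a line bundle $\cL_w\boxtimes\cL_v$ on $\cM(v)\times\cM(w)$. The section amounts to a linear map
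\[
  \SD_{v,w}:H^0\big(\cM(w),\cL_v\big)^*\longrightarrow H^0\big(\cM(v),\cL_w\big),
\]
and Le Potier's {\em strange duality conjecture} says that this map is bijective, see \cite{Dan}.

The analogue for curves is a theorem, see \cite{Bel} and \cite{MO}. On $\BP^2$, the results known to us concern special shapes of $v$ and $w$. Sheaves of rank two are treated in \cite{Dan} and \cite{Abe1}, and moduli spaces of height zero in \cite{Abe2}. Quot schemes are used in \cite{BGJ} and \cite{GL} to prove injectivity when one class has rank one and the other is sufficiently positive. The work closest to ours is by Yuan \cite{Y}, who applies the reciprocity of Derksen and Weyman \cite{DW} for a Kronecker quiver to certain pairs with one class of rank zero.

A quiver without relations only describes special moduli spaces on $\BP^2$. To reach general ones, we allow relations. Quivers with relations can be obtained from the fact that an orthogonal collection $\cS$ in a triangulated category determines an abelian category, namely its extension closure $\langle\cS\rangle$. J\o rgensen \cite{J} showed that this needs no $t$-structure. We prove a reciprocity theorem for $\langle\cS\rangle$ whenever $\cS$ is directed, see Theorem \ref{thm:A}. On $\BP^2$ we then choose $\cS$ such that the sheaves $F$ give objects of $\langle\cS\rangle$ while the sheaves $E$ give projective presentations. This leads to Theorems \ref{thm:B} and \ref{thm:C}.

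Note that we do not prove Le Potier's conjecture in full, see Remark \ref{rmk:limits}. Note also that Theorem \ref{thm:A} holds in the generality of \cite{J}, while the collections used on $\BP^2$ are those of Beilinson \cite{Bei}, whose extension closures are hearts.

\subsection{Setup and the main definitions}~

\begin{Setup}
The ground field is $\BC$. We denote by $\cC$ an essentially small $\Hom$-finite triangulated category in which idempotents split, and by $\Sigma$ its suspension.
\end{Setup}

\begin{Definition}[Directed collections]
\label{def:directed}
A sequence $\cS=\{s_1,\ldots,s_e\}$ of objects of $\cC$ is a {\em directed collection} if the following hold.
\begin{enumerate}
\item $\cC(s_i,s_i)=\BC$, and $\cC(s_i,s_j)=0$ for $i\neq j$.
\item $\cC(s_i,\Sigma^{-1}s_j)=0$ for all $i,j$.
\item $\cC(s_i,\Sigma s_j)=0$ for $i\geqslant j$.
\end{enumerate}
\end{Definition}

The first two conditions make $\cS$ a $2$-orthogonal collection in the sense of \cite{J}. By Lemma \ref{lem:algebra} we have $\langle\cS\rangle\simeq\md A$ where $A=\BC Q/I$ and $Q$ is an acyclic quiver with vertices $1,\ldots,e$. We view modules as representations, and write $P_i$ for the projective module with $\Hom_A(P_i,M)=M_i$.

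\begin{Definition}[Two kinds of semi-invariants]
\label{def:SI}
Let $\beta\in\BN^e$ and $\theta\in\BZ^e$ satisfy $\theta(\beta):=\sum\theta_i\beta_i=0$.
\begin{enumerate}
\item $\Rep(A,\beta)$ is the affine {\em scheme} of $A$-module structures on the spaces $\BC^{\beta_i}$. It is acted on by $\GL(\beta)=\prod\GL(\beta_i)$. The functions $\varphi$ with $\varphi(gM)=\prod\det(g_i)^{-\theta_i}\varphi(M)$ form the space $\SI(A,\beta)_\theta$.

\item A {\em presentation of weight $\theta$} is a morphism $f:P'\to P$ between finite ordered sums of the $P_i$, where the multiplicity of $P_i$ in $P$ minus its multiplicity in $P'$ is $\theta_i$. For $M\in\Rep(A,\beta)$ the map $\Hom_A(f,M)$ is a square matrix, with determinant denoted by $\det(f,M)$. If $g$ is an isomorphism between such sums, then $\det(g,M)$ is a constant $\det_\beta(g)$, because $Q$ is acyclic.

\item A {\em virtual semi-invariant} is a function $\Phi$ on the presentations of weight $\theta$ which is polynomial on each $\Hom_A(P',P)$ and satisfies
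\[
  \Phi(f\oplus\operatorname{id})=\Phi(f),\qquad
  \Phi(gfh)=\det\nolimits_\beta(g)\det\nolimits_\beta(h)\Phi(f)
\]
for isomorphisms $g,h$. These functions form the space $\VSI(A,\theta)_\beta$.
\end{enumerate}
\end{Definition}

For path algebras, virtual semi-invariants were introduced in \cite{IOTW}.

\subsection{Reciprocity}~

The function $\det(f,-)$ lies in $\SI(A,\beta)_\theta$, and $\det(-,M)$ lies in $\VSI(A,\theta)_\beta$. Our first main result says that the determinant is a perfect pairing. It is obtained from Lemma \ref{lem:algebra} and Theorem \ref{thm:reciprocity}.

\begin{ThmIntro}
\label{thm:A}
Let $\cS$ be a directed collection in $\cC$ and write $\langle\cS\rangle\simeq\md A$. If $\theta(\beta)=0$, then there is an isomorphism
\[
  D_A:\SI(A,\beta)_\theta^*\longrightarrow\VSI(A,\theta)_\beta,
  \qquad D_A(\ell)(f)=\ell\big(\det(f,-)\big).
\]
\end{ThmIntro}

The hereditary case is due to \cite{DW} and \cite{IOTW}, and injectivity in general is a known consequence. The new part is surjectivity. It describes the semi-invariants of the groups $\operatorname{Aut}(P')\times\operatorname{Aut}(P)$, which are typically not reductive.

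\subsection{Strange duality}~

A class $a\in K_0(\BP^2)$ has rank $r(a)$, degree $d(a)$, and second Chern character $\operatorname{ch}_2(a)$. If $r\neq0$ then its slope and discriminant are $\mu=d/r$ and $\Delta=\mu^2/2-\operatorname{ch}_2/r$. Put $p(x)=(x+1)(x+2)/2$. A class $a$ has {\em positive height} if $r(a)>0$ and
\begin{equation}
\label{equ:height}
  \Delta(a)>p\big(-|\mu(a)-\mu(X)|\big)-\Delta(X)
\end{equation}
for each exceptional bundle $X$ with $|\mu(a)-\mu(X)|<3$. This implies $\Delta(a)>\frac12$, and it holds whenever $r(a)>0$ and $\Delta(a)>1$, see \cite{DLP} and \cite[chp.\ 16]{LP}.

\begin{Definition}[Admissible pairs]
A pair $(v,w)$ is {\em admissible} if $\chi(v\otimes w)=0$, the class $v$ has positive height, and one of the following holds.
\begin{enumerate}
\item $w$ has positive height and $\mu(v)+\mu(w)>0$.
\item $r(w)=0$ and $d(w)>0$.
\end{enumerate}
\end{Definition}

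The condition on slopes is the usual one, which ensures $H^2(E\otimes F)=0$. Our second main result is the following.

\begin{ThmIntro}
\label{thm:B}
Fix a class $w$.
\begin{enumerate}
\item If $r(w)>0$, then $\SD_{v,w}$ is bijective for all but finitely many admissible pairs $(v,w)$.
\item If $r(w)=0$ and $C$ is a real number, then $\SD_{v,w}$ is bijective for all but finitely many admissible pairs $(v,w)$ with $\Delta(v)\leqslant C$.
\end{enumerate}
\end{ThmIntro}

The third main result gives an explicit bound along each ray.

\begin{ThmIntro}
\label{thm:C}
Let $(v,w)$ be admissible. Choose an integer $k$ such that the larger root of the Hilbert polynomial of $v$ lies strictly between $k-2$ and $k$. Write
\[
  w=-\beta_1[\cO(k-2)]+\beta_2[\cO(k-1)]-\beta_3[\cO(k)].
\]
Then $\SD_{Nv,w}$ is bijective for each integer $N>2(|\beta_1|+|\beta_2|+|\beta_3|)^2$.
\end{ThmIntro}

\subsection{Organisation}~

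Section \ref{sec:background} records known results. Section \ref{sec:reciprocity} proves Theorem \ref{thm:A}. Section \ref{sec:extension} gives a criterion for semi-invariants to extend from the semistable modules to all modules. Sections \ref{sec:presentations} and \ref{sec:walls} compare the two sides of Theorem \ref{thm:A} with the two sides of strange duality. Section \ref{sec:SD} proves Theorems \ref{thm:B} and \ref{thm:C}, and Section \ref{sec:example} works out the case of Hilbert schemes of points.

\section{Background}
\label{sec:background}

This section records what we need on directed collections, semi-invariants, and sheaves.

\begin{Lemma}
\label{lem:algebra}
If $\cS$ is a directed collection, then $\langle\cS\rangle\simeq\md\BC Q/I$ with $Q$ acyclic, and the $s_i$ correspond to the simple modules.
\end{Lemma}

\begin{proof}
By \cite[thm.\ 3.5]{J}, the category $\langle\cS\rangle$ is an abelian length category with simple objects $s_i$, and $\Ext^1(s_i,s_j)\cong\cC(s_i,\Sigma s_j)$. Suppose that $s_j$ occurs in a radical layer of an object, other than the top. Then $\Ext^1(s_i,s_j)\neq0$ for some $s_i$ in the preceding layer, so $i<j$. Hence Loewy lengths are at most $e$. The $\Hom$ and $\Ext^1$ spaces are finite dimensional, so there is a projective generator by \cite[sec.\ 8]{G}. The Gabriel quiver is acyclic by Definition \ref{def:directed}(iii).
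\end{proof}

A representation $N$ of an acyclic quiver has the standard projective resolution
\[
  f_N:\bigoplus_{a:i\to j}P_j\otimes N_i\longrightarrow\bigoplus_iP_i\otimes N_i .
\]

\begin{Theorem}[{\cite[thm.\ 1]{DW}, see also \cite{SV}}]
\label{thm:DW}
Let $Q$ be acyclic. The semi-invariants on $\Rep(\BC Q,\beta)$ are spanned by the functions $M\mapsto\det(f_N,M)$. The semi-invariants on $\Rep(\BC Q,\alpha)$ are spanned by the functions $N\mapsto\det(f_N,M)$. In each case the fixed representation runs through those for which the matrix is square.
\end{Theorem}

\begin{Remark}[Theta functions]
\label{rmk:theta}
For a class $a$, let $\cL_a$ be the line bundle with fibre $\det\RG(a\otimes F)^{-1}$ at $F$. It is defined on any family of perfect complexes on $\BP^2$.

Let $(v,w)$ be admissible. The stacks $\cM(v)$ and $\cM(w)$ are smooth and irreducible with projective moduli spaces. For $E\in\cM(v)$ and $F\in\cM(w)$, the complex $\RG(E\otimes F)$ has cohomology only in degrees $0$ and $1$. Its determinant is the section $\Theta$ of $\cL_w\boxtimes\cL_v$ which defines $\SD_{v,w}$, see \cite{Dan}. Fixing one variable gives sections $\Theta_F$ on $\cM(v)$ and $\Theta_E$ on $\cM(w)$, defined up to scalars. If the $\Theta_F$ span $H^0(\cM(v),\cL_w)$, then $\SD_{v,w}$ is surjective. If the $\Theta_E$ span $H^0(\cM(w),\cL_v)$, then it is injective.
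\end{Remark}

A sheaf $E$ is {\em prioritary} if it is torsion free and $\Ext^2(E,E(-1))=0$. A family is {\em complete} if its Kodaira--Spencer maps are surjective.

\begin{Theorem}[{Dr\'ezet and Le Potier, see \cite{Dre} and \cite[sec.\ 18.3]{LP}}]
\label{thm:DLP}
In a complete family of prioritary sheaves of positive height over a smooth base, the sheaves which are not semistable form a closed subset of codimension at least two.
\end{Theorem}

\begin{Remark}[The Beilinson collections]
\label{rmk:Beilinson}
For $k\in\BZ$ there is a directed collection
\[
  \cS_k=\{s_1,s_2,s_3\}=\{\Sigma^2\cO(k-2),\ \Sigma\cO(k-1),\ \cO(k)\}
\]
in $\mathscr D^{\rm b}(\Coh\BP^2)$. By \cite{Bei} we have $\langle\cS_k\rangle\simeq\md B$, and this extends to a derived equivalence. The algebra $B$ has global dimension two. It has three arrows $1\to2$, three arrows $2\to3$, and six relations. The Euler form of $\BP^2$ is therefore given on dimension vectors by
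\begin{equation}
\label{equ:Tits}
  \chi(a,b)=a_1b_1+a_2b_2+a_3b_3-3a_1b_2-3a_2b_3+6a_1b_3 .
\end{equation}
The module corresponding to $M\in\langle\cS_k\rangle$ has $M_i=\RG(G_i\otimes M)$, where
\[
  (G_1,G_2,G_3)=\big(\cO(-k-1),\ \Omega^1(1-k),\ \cO(-k)\big)
\]
is a strong exceptional collection. The assignment $P_i\mapsto G_i$ extends to a contravariant fully faithful functor $G$. A presentation $f:P'\to P$ hence gives a complex $E_f=[G(P)\to G(P')]$ in degrees $-1$ and $0$, and
\begin{equation}
\label{equ:evaluation}
  \RG(E_f\otimes M)=\big[\Hom_B(P,M)\xrightarrow{\Hom_B(f,M)}\Hom_B(P',M)\big].
\end{equation}
\end{Remark}

\section{Reciprocity for quivers with relations}
\label{sec:reciprocity}

This section proves Theorem \ref{thm:A} by writing $A$ as a coequaliser of path algebras.

\begin{Setup}
In this section $A=\BC Q/I$ with $Q$ acyclic, $H=\BC Q$, and $\theta(\beta)=0$. The ideal $I$ is generated by $\rho_1,\ldots,\rho_m$, each a linear combination of parallel paths of positive length.
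\end{Setup}

\begin{Remark}
\label{rmk:VSI}
(i): Call $\Hom_A(P',P)$ {\em minimal} if $P'$ and $P$ have no common summand. A general element of any space of presentations is isomorphic to $f\oplus\operatorname{id}$ with $f$ in the minimal space, and each such $f$ occurs in this way. So a virtual semi-invariant which vanishes on a dense subset of one space vanishes on all of them.

(ii): Let $\pi$ be a homomorphism between algebras of the above form which fixes the vertices. Applying $\pi$ to the entries of presentations gives a pullback map $\pi^*$ on virtual semi-invariants. Restriction of modules gives a homomorphism $\pi^\sharp$ between the coordinate rings of the module schemes, in the same direction as $\pi$. It sends $\det(f,-)$ to $\det(\pi f,-)$, so
\begin{equation}
\label{equ:natural}
  \pi^*D(\ell)=D(\ell\circ\pi^\sharp).
\end{equation}
\end{Remark}

\begin{Lemma}
\label{lem:injective}
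The functions $\det(f,-)$ with $f$ of weight $\theta$ span $\SI(A,\beta)_\theta$. Hence $D_A$ is injective.
\end{Lemma}

\begin{proof}
The group $\GL(\beta)$ is linearly reductive, so $\SI(H,\beta)_\theta\to\SI(A,\beta)_\theta$ is surjective. By Theorem \ref{thm:DW}, the source is spanned by functions $\det(f,-)$ where the weight of $f$ agrees with $\theta$ on the support of $\beta$. If $\beta_i=0$ then we can add copies of $P_i$ to either term of $f$ without changing the function. So we can arrange that the weight is $\theta$.
\end{proof}

The next lemma is a form of the First Fundamental Theorem of \cite{IOTW}. We give a proof since we need to keep track of $\beta$.

\begin{Lemma}
\label{lem:hereditary}
The map $D_H$ is surjective.
\end{Lemma}

\begin{proof}
Let $\Phi\in\VSI(H,\theta)_\beta$. Form $\widetilde Q$ from $Q$ by adding a source $0$ with many arrows to each vertex. Extend $\theta$ and $\beta$ by $\theta_0=1$ and $\beta_0=0$. If there are enough new arrows, then all entries of $\alpha=\sum_{i\geqslant0}\theta_i\underline{\dim}\,P_i$ are positive. Deleting the summands $P_0$ of a presentation and applying $\Phi$ defines a virtual semi-invariant $\widetilde\Phi$ for $\widetilde Q$.

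For $N\in\Rep(\BC\widetilde Q,\alpha)$ the presentation $f_N$ has weight $\theta$. By Definition \ref{def:SI}(iii), the polynomial $N\mapsto\widetilde\Phi(f_N)$ is a semi-invariant with character
\[
  g\longmapsto\prod_i\det(g_i)^{\beta_i-\sum_{a:i\to j}\beta_j}.
\]
The character of $N\mapsto\det(f_N,M)$ is given by the same formula with $\underline{\dim}\,M$ in place of $\beta$. The character determines the dimension vector, because $\widetilde Q$ is acyclic and each $\alpha_i$ is positive. By Theorem \ref{thm:DW} there are hence modules $M^{(j)}$ of dimension vector $\beta$ and scalars $c_j$ such that
\[
  \Psi=\widetilde\Phi-\sum c_j\det(-,M^{(j)})
\]
vanishes at each $f_N$.

The $f_N$ lie in a single space of presentations. An injective element of this space has a cokernel $N$ of dimension vector $\alpha$, and it is isomorphic to $f_N$ since both are resolutions of $N$ with the same terms. The injective elements are dense, so $\Psi=0$ by Remark \ref{rmk:VSI}(i). Thus $\Phi=\sum c_j\det(-,M^{(j)})$, which is in the image of $D_H$.
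\end{proof}

\begin{Theorem}
\label{thm:reciprocity}
The map $D_A$ is bijective.
\end{Theorem}

\begin{proof}
By Lemma \ref{lem:injective} only surjectivity remains. Add to $Q$ an arrow $z_l$ parallel to $\rho_l$ for each $l$. The new quiver is acyclic, and we denote its path algebra by $H'$. There are homomorphisms
\[
  \partial_0,\partial_1:H'\to H,\qquad \partial_0(z_l)=0,\quad \partial_1(z_l)=\rho_l,
\]
which are the identity on $H$. The projection $\pi:H\to A$ satisfies $\pi\partial_0=\pi\partial_1$.

Let $\Phi\in\VSI(A,\theta)_\beta$. Lemma \ref{lem:hereditary} gives $\pi^*\Phi=D_H(\ell)$ for a functional $\ell$ on $\SI(H,\beta)_\theta$. By Equation \eqref{equ:natural},
\[
  D_{H'}(\ell\circ\partial_0^\sharp)=\partial_0^*\pi^*\Phi=\partial_1^*\pi^*\Phi=D_{H'}(\ell\circ\partial_1^\sharp).
\]
Since $D_{H'}$ is injective, $\ell$ vanishes on $(\partial_1^\sharp-\partial_0^\sharp)\big(\SI(H',\beta)_\theta\big)$.

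The ring $\BC[\Rep(H',\beta)]$ is a polynomial ring over $\BC[\Rep(H,\beta)]$ in the entries of the matrices $z_l$. The map $\partial_0^\sharp$ sends these entries to zero, and $\partial_1^\sharp$ sends them to the entries of the $\rho_l$. So the image of $\partial_1^\sharp-\partial_0^\sharp$ is the ideal generated by the entries of the $\rho_l$. We get an exact sequence of $\GL(\beta)$-modules
\[
  \BC[\Rep(H',\beta)]\xrightarrow{\partial_1^\sharp-\partial_0^\sharp}\BC[\Rep(H,\beta)]\xrightarrow{\pi^\sharp}\BC[\Rep(A,\beta)]\to0 .
\]
It stays exact on semi-invariants of weight $\theta$ by linear reductivity. Hence $\ell=\bar\ell\circ\pi^\sharp$ for a functional $\bar\ell$ on $\SI(A,\beta)_\theta$, and $\pi^*\Phi=\pi^*D_A(\bar\ell)$. Each presentation over $A$ lifts to $H$, so $\Phi=D_A(\bar\ell)$.
\end{proof}

\section{Extending semi-invariants from the semistable modules}
\label{sec:extension}

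The scheme $\Rep(A,\beta)$ need not be normal or reduced, so its semi-invariants can differ from those of its semistable part. This section shows when they agree. The method is due to Teleman \cite{T}, see also \cite{HL}.

\begin{Setup}
We keep the setup of Section \ref{sec:reciprocity} and write $X=\Rep(H,\beta)$ and $Y=\Rep(A,\beta)$. Then $Y$ is the fibre over zero of the map
\[
  \rho:X\to T=\bigoplus_{\rho_l:i\to j}\Hom(\BC^{\beta_i},\BC^{\beta_j})
\]
given by the relations. The Tits form is $\chi=\chi_Q+\chi_\rho$, where $\chi_Q$ is the Euler form of $Q$ and $\chi_\rho(a,b)=\sum_{\rho_l:i\to j}a_ib_j$. Let $\cL$ be the equivariant line bundle with fibre $\bigotimes\det(M_i)^{-\theta_i}$. Its invariant sections on $Y$ form $\SI(A,\beta)_\theta$.
\end{Setup}

A module $M$ is {\em $\theta$-semistable} if $\theta(M)=0$ and $\theta(M')\leqslant0$ for each submodule $M'$. These modules form open subschemes $X^\theta$ and $Y^\theta$. A {\em step} of $M$ is a term of its Harder--Narasimhan filtration for the slope $\theta/\dim$, other than $0$ and $M$. If $\theta(M)=0$ and $M'$ is a step, then $\theta(M')>0$ and $\Hom(M',M/M')=0$.

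\begin{Proposition}
\label{pro:extension}
Assume that $\rho$ is a submersion at each point of $Y^\theta$, and that
\begin{equation}
\label{equ:star}
  \chi(M',M/M')<\theta(M')\quad\mbox{for each $M\in Y$ and each step $M'$ of $M$.}
\end{equation}
Then restriction is an isomorphism $\SI(A,\beta)_\theta\to H^0(Y^\theta,\cL)^{\GL(\beta)}$.
\end{Proposition}

\begin{proof}
Let $K=\bigwedge^\bullet T^*\otimes\cL$ be the Koszul complex of $\rho$, twisted by $\cL$. Since $X$ is affine we have $H^0(X,K)=H^0(Y,\cL)$. Since $\rho$ is a submersion along $Y^\theta$ we have $H^0(X^\theta,K)=H^0(Y^\theta,\cL)$. So it is enough to show that $H_S^*(K)$ has no invariants for each Harder--Narasimhan stratum $S\subseteq X\setminus X^\theta$. These strata are smooth and locally closed, see \cite{R}. If $S$ does not meet $Y$, then $K$ is exact near $S$ and there is nothing to prove.

Let $S$ contain $M\in Y$, with filtration $0=M^0\subset\cdots\subset M^q=M$ whose quotients have dimension vectors $a^1,\ldots,a^q$. Split the filtration as vector spaces, and let the one parameter subgroup $\lambda$ act on the $i$'th quotient with weight $\lambda_i$, where $\lambda_1>\cdots>\lambda_q$. Let $Z\subseteq S$ be the locus of representations which respect the splitting, and let $N$ be the normal bundle of $S$. The weights of $\lambda$ on $N|_Z$ are negative. By \cite[sec.\ 2]{T}, if $\cV$ is an equivariant vector bundle such that all weights on $(\cV\otimes\det N)|_Z$ are negative, then $H_S^*(\cV)$ has no invariants.

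The bundle $N|_Z$ is the negative weight part of $X$ modulo the negative weight part of the Lie algebra of $\GL(\beta)$. So $\det N$ has weight $\sum_{i<j}(\lambda_i-\lambda_j)\chi_Q(a^i,a^j)$. The largest weight on $\bigwedge^\bullet T^*$ is $\sum_{i<j}(\lambda_i-\lambda_j)\chi_\rho(a^i,a^j)$. The weight of $\cL$ is $-\sum_i\lambda_i\theta(a^i)$. The sum of these three numbers is
\[
  \sum_{i=1}^{q-1}(\lambda_i-\lambda_{i+1})\big(\chi(M^i,M/M^i)-\theta(M^i)\big),
\]
which is negative by \eqref{equ:star}. So the vanishing holds for each term of $K$, and hence for $K$.
\end{proof}

\section{Sheaves of class $v$ as presentations}
\label{sec:presentations}

This section turns sections on $\cM(v)$ into virtual semi-invariants.

\begin{Setup}
\label{set:plane}
Fix an admissible pair $(v,w)$. The Hilbert polynomial of $v$ is
\[
  \chi\big(v(x)\big)=\tfrac12r(v)\big((x-c_v)^2-R_v^2\big),\qquad
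  c_v=-\mu(v)-\tfrac32,\quad R_v=\sqrt{2\Delta(v)+\tfrac14}>1 .
\]
Fix $k\in\BZ$ with $k-2<c_v+R_v<k$, and use the notation of Remark \ref{rmk:Beilinson}. Define $\beta\in\BZ^3$ by $-w=\sum\beta_i[s_i]$ and put $\theta(a)=-\chi(v\otimes a)$. Then $\theta(\beta)=0$ and
\[
  \theta_1=-\chi\big(v(k-2)\big)>0,\qquad\theta_2=\chi\big(v(k-1)\big),\qquad\theta_3=-\chi\big(v(k)\big)<0 .
\]
By \eqref{equ:evaluation}, the complex $E_f$ has class $v$ precisely when $f$ has weight $\theta$.
\end{Setup}

\begin{Lemma}
\label{lem:codim}
Assume $\theta_2\neq0$ or $\theta_1\geqslant3$. In each space of presentations of weight $\theta$, the complex $E_f$ is a semistable sheaf for $f$ outside a closed subset of codimension at least two.
\end{Lemma}

\begin{proof}
Call $f$ {\em good} if $E_f$ is a prioritary sheaf. This is an open condition. The family over the good locus is complete, because there are no higher extensions between the $G_i$. By Theorem \ref{thm:DLP} it is enough to show that $f$ is good outside codimension two.

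Step 1: Let $V$ be the minimal space. The bundle $\mathscr Hom(G(P),G(P'))$ is a sum of copies of $\Omega^1(2)$, $\cO(1)$, and $T_{\BP^2}(-1)$, so it is globally generated. Hence the pairs $(f,x)$ for which $G(f)$ is not injective on the fibre at $x$ form an irreducible variety of dimension $\dim V+1-r(v)$. If $r(v)=1$, then this variety dominates $V$, since $v$ is not the class of a line bundle. For each value of $r(v)$ it follows that the degeneracy locus of $G(f)$ is finite for $f$ outside codimension two. For such $f$, the complex $E_f$ is a torsion free sheaf. It is prioritary because $\Ext^1(G_i,G_j(-1))=0$ for $i<j$ and $\Ext^2(G_i,G_j(-1))=0$ for $|i-j|\leqslant1$.

Step 2: Suppose $\theta_2=0$, and let $V'$ be obtained from $V$ by adding one copy of $P_2$ to each term. Let $V'_0$ be the hyperplane where the component $P_2\to P_2$ is zero. Cancelling this component gives a smooth map $V'\setminus V'_0\to V$ which preserves $E_f$. So it is enough to find one good point of $V'_0$. We have $-\theta_3=\theta_1+r(v)>3$. The cokernel of a general morphism
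\[
  \cO(-2)\oplus\cO(-1)^{\theta_1-3}\longrightarrow\cO^{-\theta_3-3}\oplus\cO(1)
\]
is prioritary by the argument of Step 1. Write it as $E(k)$. The only non-zero cohomology groups of $E(k-2)$, $E(k-1)$, and $E(k)$ have dimensions
\[
  h^1\big(E(k-2)\big)=\theta_1,\quad h^0\big(E(k-1)\big)=h^1\big(E(k-1)\big)=1,\quad h^0\big(E(k)\big)=-\theta_3 .
\]
Beilinson's theorem hence gives $E\cong E_f$ with $f\in V_0'$.

Step 3: In an arbitrary space, the components $P_i\to P_i$ of $f$ form a scalar matrix whose sides differ by $\theta_i$. Outside codimension two, these three matrices have maximal rank, except that the second may have corank one when $\theta_2=0$. On this open set, Gaussian elimination locally gives smooth maps to $V$ or $V'$ which preserve $E_f$.
\end{proof}

\begin{Proposition}
\label{pro:presentations}
Assume $\theta_2\neq0$ or $\theta_1\geqslant3$.
\begin{enumerate}
\item If $\beta\in\BN^3$, then there is an injection $H^0(\cM(v),\cL_w)\to\VSI(B,\theta)_\beta$. If $F\in\cM(w)$ and $\Sigma F\in\langle\cS_k\rangle$, then it sends $\Theta_F$ to a non-zero scalar times $\det(-,\Sigma F)$.
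\item If $\beta\notin\BN^3$, then $H^0(\cM(v),\cL_w)=0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Choose generators of the three lines $\det\RG(G_i\otimes w)$. They trivialise $\cL_w$ on each family $E_f$. A section on $\cM(v)$ therefore pulls back to a function on the semistable locus of each space of presentations. It extends to a polynomial $\Phi$ by Lemma \ref{lem:codim}. The families are complete and $\cM(v)$ is irreducible, so $\Phi=0$ only for the zero section.

(i): Represent $w$ by $\Sigma^{-1}M$ with $M=\bigoplus s_i^{\beta_i}$. By \eqref{equ:evaluation}, an isomorphism of presentations changes the trivialisation by the factors $\det_\beta$. So $\Phi$ is a virtual semi-invariant. The same equation shows that the pullback of $\Theta_F$ is $\det(-,\Sigma F)$ times a unit, and the unit is constant by Lemma \ref{lem:codim}.

(ii): A scalar $t$ on $G_i$ acts on $\det\RG(G_i\otimes w)$ by $t^{-\beta_i}$. Hence $\Phi(f\oplus t\operatorname{id}_{P_i})=t^{\beta_i}\Phi(f)$ for $t\neq0$. The left hand side is a polynomial in $t$, so $\beta_i<0$ forces $\Phi=0$.
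\end{proof}

\section{Sheaves of class $w$ as modules}
\label{sec:walls}

This section turns sections on $\cM(w)$ into sections on the semistable modules. We keep Setup \ref{set:plane}.

\begin{Setup}
For $R>1$ put
\[
  c=c(R)=
  \begin{cases}
    \mu(w)-\sqrt{R^2+2\Delta(w)}&\mbox{if $r(w)>0$,}\\
    \operatorname{ch}_2(w)/d(w)&\mbox{if $r(w)=0$,}
  \end{cases}
  \qquad
  \vartheta_R=\operatorname{ch}_2-cd-\tfrac12(R^2-c^2)r .
\]
Then $\vartheta_R(w)=0$. By Riemann--Roch, $c(R_v)=c_v$ and $\theta=-r(v)\vartheta_{R_v}$. Moreover,
\begin{equation}
\label{equ:omega}
  \mbox{if $R'>R$ then $\vartheta_{R'}-\vartheta_R$ is a positive multiple of $\omega=r(w)d-d(w)r$.}
\end{equation}
For $t>0$ let $\sigma_{s,t}$ be the Bridgeland stability condition of \cite{ABCH}. It has a slicing $\cP$ for which $\cP(0,1]$ is the tilt of $\Coh\BP^2$ at the slope $s$. Its slope function is
\[
  \nu=\big(\operatorname{ch}_2-sd+\tfrac12(s^2-t^2)r\big)/(d-sr)
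\]
up to a positive factor. On the semicircle $(s-c)^2+t^2=R^2$ we have $\vartheta_R=(d-sr)(\nu-\nu(w))$. For $(s,t)$ on this semicircle, let $\cW_R$ be the abelian category of semistable objects of $\cP(0,1]$ with $\vartheta_R=0$. Let $\cM_R$ be the stack of its objects of class $w$.
\end{Setup}

\begin{Remark}
\label{rmk:Bridgeland}
We will use the following known facts.
\begin{enumerate}
\item $\cW_R$ does not depend on the point of the semicircle. Its objects satisfy $d^2\geqslant2r\operatorname{ch}_2$. For large $R$ we have $\cM_R=\cM(w)$. See \cite[sec.\ 6]{ABCH} and \cite[sec.\ 6]{MS}.
\item $\Ext^2(F,F')=0$ for $F,F'\in\cW_R$. This is shown for stable objects in \cite[sec.\ 2]{LZ}, and the general case follows by taking extensions.
\item If $j\in\BZ$ and $(s-j+1)^2+t^2<1$, then $\langle\cS_j\rangle=\cP(\phi,\phi+1]$ for some $0<\phi<1$, see \cite[prop.\ 7.5]{ABCH}.
\end{enumerate}
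\end{Remark}

\begin{Lemma}
\label{lem:King}
If $j-2<c(R)+R<j$, then $\Sigma\cW_R$ is the category of $(-\vartheta_R)$-semistable modules in $\langle\cS_j\rangle$. The map $\rho$ is a submersion at each such module.
\end{Lemma}

\begin{proof}
Choose $(s,t)$ so close to the right end of the semicircle that Remark \ref{rmk:Bridgeland}(iii) applies. Let $\psi\in(0,1)$ be the phase of $w$. The form $\vartheta_R$ is positive on phases in $(\psi,\psi+1)$ and negative on phases in $(\psi+1,\psi+2)$.

The object $\Sigma\cO(j-2)$ lies in $\cP(0,1]$ and in $\Sigma^{-1}\langle\cS_j\rangle$, so it lies in $\cP(0,\phi]$. Since $c-R<j-2<c+R$, it has $\vartheta_R>0$. Hence $\psi<\phi$, so $\Sigma\cW_R=\cP(\psi+1)$ is contained in $\langle\cS_j\rangle$. An object of $\langle\cS_j\rangle$ has phase larger than $\psi+1$ if and only if $-\vartheta_R$ is positive on it. This proves the first claim. The cokernel of the derivative of $\rho$ at $M$ is $\Ext^2(M,M)$, which is zero by Remark \ref{rmk:Bridgeland}(ii).
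\end{proof}

In particular, $\cM_R$ is smooth of dimension $-\chi(w,w)$. The same $j$ works for all $R'$ near $R$, and there are only finitely many dimension vectors of submodules. So there are open substacks $\cM_R^+$ and $\cM_R^-$ of $\cM_R$ which equal $\cM_{R'}$ for $R'$ slightly larger, respectively smaller, than $R$.

The proof of the next lemma follows the pattern of Dr\'ezet and Le Potier's estimates for sheaves. Related results for primitive classes are in \cite{LZ}.

\begin{Lemma}
\label{lem:wall}
The complement of $\cM_R^+$ in $\cM_R$ has codimension at least two.
\end{Lemma}

\begin{proof}
Put $y=d-cr$. A non-zero object of $\cW_R$ has $y>0$, as can be seen at the top of the semicircle. Put $u=r/y$. For classes $a,b$ of such objects, and for $w$, Riemann--Roch gives
\begin{equation}
\label{equ:Euler}
  \chi(a,b)=y(a)y(b)\Big(-1+(R^2+1)u(a)u(b)+\tfrac32\big(u(a)-u(b)\big)\Big).
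\end{equation}
Put $u_0=(R^2+1)^{-1/2}$. Then $\chi(a,a)>0$ if and only if $|u(a)|>u_0$. We have $0\leqslant u(w)<u_0$, because $r(w)=0$ or $\Delta(w)>\frac12$.

By \eqref{equ:omega}, the stack $\cM_R^+$ consists of the objects which are semistable in $\cW_R$ for the slope $-u$. Consider the objects whose Harder--Narasimhan factors for this slope have classes $a_1,\ldots,a_q$ with $q\geqslant2$. Then $u(a_1)<u(w)<u(a_q)$. Since $\Ext^2$ vanishes on $\cW_R$, we have $\chi(a_i,a_j)\leqslant0$ for $i<j$, and these objects form a set of dimension at most $-\sum_{i\geqslant j}\chi(a_i,a_j)$. Its codimension is hence at least $-\sum_{i<j}\chi(a_i,a_j)$. Assume that this number is at most one. There are three cases, and each leads to a contradiction.
\begin{itemize}[itemsep=4pt]
\item Suppose $|u(a_1)|\leqslant u_0$ and $|u(a_q)|\leqslant u_0$. Then \eqref{equ:Euler} gives
\[
  \chi(a_1,a_q)\leqslant\tfrac32\big(r(a_1)d(a_q)-r(a_q)d(a_1)\big)\leqslant-\tfrac32,
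\]
contrary to the assumption.

\item Suppose $u(a_1)<-u_0$. Then $\chi(a_1,w)\geqslant\chi(a_1,a_1)-1\geqslant0$. But \eqref{equ:Euler} gives $\chi(a_1,w)<0$.

\item Suppose $u(a_q)>u_0$. Then $\chi(w,a_q)\geqslant\chi(a_q,a_q)-1\geqslant0$. If $r(w)=0$, this contradicts \eqref{equ:Euler}, so let $r(w)>0$. A stable factor $X$ of the last Harder--Narasimhan factor has class proportional to $a_q$. It is a brick with $\chi(X,X)>0$ and $\Ext^2(X,X)=0$, so it is exceptional. By \cite{KO} it is a shift of an exceptional bundle, and it has positive rank. Since $\mu=c+1/u$ and $(\mu-c)^2=R^2+2\Delta$ on the kernel of $\vartheta_R$, the number $z=\mu(w)-\mu(X)$ satisfies $0<z\leqslant\sqrt{2\Delta(w)}$. The inequality $\chi(w,X)\geqslant0$ reads
\[
  p(-z)\geqslant\Delta(w)+\Delta(X).
\]
For $z<3$ this contradicts \eqref{equ:height}. For $z\geqslant3$ it contradicts $p(-z)<z^2/2\leqslant\Delta(w)$. \qedhere
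\end{itemize}
\end{proof}

\begin{Proposition}
\label{pro:modules}
There is a dense open substack $\cU\subseteq\cM_{R_v}$ which is also open in $\cM(w)$, and an injection
\[
  H^0\big(\cM(w),\cL_v\big)\longrightarrow H^0\big(\cM_{R_v},\cL_v\big)
\]
which commutes with restriction to $\cU$. If $\cM_{R_v}$ is empty, this means that the source is zero.
\end{Proposition}

\begin{proof}
Let $R$ decrease from a large value to $R_v$. By compactness, $\cM_R$ changes only at finitely many values. At each value, $\cM_R^+$ is dense in the smooth stack $\cM_R$ and sections extend uniquely from $\cM_R^+$ to $\cM_R$, by Lemma \ref{lem:wall}. So we can let $\cU$ be the intersection of the $\cM_R$ with $R\geqslant R_v$. It remains to show that restriction from $\cM_R$ to $\cM_R^-$ is injective for $R>R_v$.

Use Lemma \ref{lem:King} to view the objects of $\cM_R$ as modules. By \eqref{equ:evaluation}, a section of $\cL_v$ is then a semi-invariant function $\varphi$ of weight $\theta$ on the $(-\vartheta_R)$-semistable modules. A module $M$ outside $\cM_R^-$ has a submodule $M'$ with $\vartheta_R(M')=0$ and $\omega(M')>0$. By \eqref{equ:omega} we have $\theta(M')>0$. Let $\lambda$ act with weight one on $M'$ and weight zero on a vector space complement. As $t\to0$, the module $\lambda(t)M$ tends to $M'\oplus M/M'$, which is still $(-\vartheta_R)$-semistable. Since $\varphi(\lambda(t)M)=t^{-\theta(M')}\varphi(M)$, we get $\varphi(M)=0$. So a section which vanishes on $\cM_R^-$ vanishes at every point of the reduced stack $\cM_R$.
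\end{proof}

\section{Strange duality}
\label{sec:SD}

This section proves Theorem \ref{thm:criterion} and deduces Theorems \ref{thm:B} and \ref{thm:C} from it.

\begin{Theorem}
\label{thm:criterion}
In Setup \ref{set:plane}, assume the following.
\begin{enumerate}
\item $\theta_2\neq0$ or $\theta_1\geqslant3$.
\item $\chi(M',M/M')<\theta(M')$ for each $M\in\langle\cS_k\rangle$ of class $-w$ and each step $M'$ of $M$.
\end{enumerate}
Then $\SD_{v,w}$ is bijective.
\end{Theorem}

\begin{proof}
If $\beta\notin\BN^3$, then $\cM_{R_v}$ is empty by Lemma \ref{lem:King}. Both spaces are then zero by Propositions \ref{pro:presentations}(ii) and \ref{pro:modules}. So let $\beta\in\BN^3$. Lemma \ref{lem:King} and Propositions \ref{pro:extension} and \ref{pro:modules} give
\begin{equation}
\label{equ:chain}
  H^0\big(\cM(w),\cL_v\big)\hookrightarrow H^0\big(\cM_{R_v},\cL_v\big)\cong\SI(B,\beta)_\theta .
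\end{equation}

Let $f$ be a presentation for which $E_f$ is a semistable sheaf. The map \eqref{equ:chain} sends $\Theta_{E_f}$ to $\det(f,-)$, since they agree on $\cU$ by \eqref{equ:evaluation}. If a functional $\ell$ vanishes on these determinants, then $D_B(\ell)=0$ by Lemma \ref{lem:codim} and Remark \ref{rmk:VSI}(i), so $\ell=0$. Hence the determinants span $\SI(B,\beta)_\theta$, and the $\Theta_E$ span $H^0(\cM(w),\cL_v)$.

Since $\cU$ is dense in the reduced stack $\cM_{R_v}$, the evaluations at the modules $\Sigma F$ with $F\in\cU$ span $\SI(B,\beta)_\theta^*$. By Theorem \ref{thm:reciprocity}, the functions $\det(-,\Sigma F)$ span $\VSI(B,\theta)_\beta$. By Proposition \ref{pro:presentations}(i), the $\Theta_F$ therefore span $H^0(\cM(v),\cL_w)$. Now apply Remark \ref{rmk:theta}.
\end{proof}

For $M'\subseteq M$ with $M$ of dimension vector $\beta$, Equation \eqref{equ:Tits} gives
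\begin{equation}
\label{equ:bound}
  \chi(M',M/M')\leqslant\tfrac14(\beta_1^2+\beta_2^2+\beta_3^2)+6\beta_1\beta_3\leqslant2(\dim M)^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Replacing $v$ by $Nv$ preserves admissibility, $k$, and $\beta$, and multiplies $\theta$ by $N$. The new weight is at least $N$ on each step, so Theorem \ref{thm:criterion}(ii) holds by \eqref{equ:bound}. Part (i) holds since $N\geqslant3$.
\end{proof}

For Theorem \ref{thm:B} we must also allow $R_v$ to tend to infinity. If $r(w)>0$, put $\vartheta_\infty=d-\mu(w)r$. As $R\to\infty$, the ray through $\vartheta_R$ tends to the ray through $\vartheta_\infty$, and $c(R)+R$ tends to $\mu(w)$. For $R=\infty$ we interpret $c(R)+R$ as $\mu(w)$.

\begin{Lemma}
\label{lem:near}
In Setup \ref{set:plane}, let $1<R\leqslant\infty$ satisfy $k-2<c(R)+R<k$. Let $M\in\langle\cS_k\rangle$ be $(-\vartheta_R)$-semistable of class $-w$. If $M'$ is a step of $M$ for $\theta$ with $\vartheta_R(M')=0$, then $\chi(M',M/M')\leqslant0$.
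\end{Lemma}

\begin{proof}
The modules $M'$ and $M''=M/M'$ are $(-\vartheta_R)$-semistable, and $\Hom(M',M'')=0$. If $R<\infty$, then $\Ext^2(M',M'')=0$ by Lemma \ref{lem:King} and Remark \ref{rmk:Bridgeland}(ii), and the claim follows.

Let $R=\infty$. Apply Remark \ref{rmk:Bridgeland}(iii) with $s=\mu(w)$ and $t$ small. It shows that the $(-\vartheta_\infty)$-semistable modules form $\cP(1)$. An object of $\cP(1)$ has only the cohomology sheaves $\mathscr H^{-1}$ and $\mathscr H^0$. The first is zero or slope semistable of slope $\mu(w)$, and the second has finite length. Each skyscraper sheaf $\cO_x$ is a simple object of $\cP(1)$.

On the two dimensional space $\{\vartheta_\infty=0\}$, the form
\[
  \theta-\frac{\theta(\cO_x)}{\dim\cO_x}\dim
\]
vanishes at $\cO_x$, so it is a multiple of $r$. Here $\dim$ is dimension as a module. The form is positive at $-w$ because $\theta(\cO_x)=-r(v)<0$. It is therefore non-negative on $\cP(1)$, so $\cO_x$ has the smallest slope $\theta/\dim$ in $\cP(1)$. Each non-zero quotient of $M'$ has larger slope than $M''$, so no $\cO_x$ is a quotient of $M'$. Hence $\mathscr H^0(M')=0$ and $M'=\Sigma F'$ for a sheaf $F'$.

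Put $F''=\mathscr H^{-1}(M'')$. Then $\Hom(F',F'')\subseteq\Hom(M',M'')=0$, and $\Ext^2(F',F'')=\Hom(F'',F'(-3))^*=0$ by slope semistability. Hence
\[
  \chi(M',M'')=\chi(F',F'')-r(F')\operatorname{length}\mathscr H^0(M'')\leqslant0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Assume that there is an infinite sequence of distinct classes $v$ for which $\SD_{v,w}$ is not bijective, with $\Delta(v)\leqslant C$ in case (ii). Passing to a subsequence, we can assume that $R_v$ tends to some $R$. We have $R\geqslant\sqrt5/2$, and $R$ is finite in case (ii). Fix $k$ with $k-2<c(R)+R<k$. After discarding finitely many terms, Setup \ref{set:plane} holds with this $k$, so $\beta$ is fixed. The weights $\theta$ are distinct lattice points. Hence $\|\theta\|\to\infty$, and $\theta/\|\theta\|$ tends to a positive multiple of $-\vartheta_R$. We get a contradiction by showing that Theorem \ref{thm:criterion} applies far out in the sequence.

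If $\theta_2=0$, then $\theta_1=r(v)(R_v-\frac12)$ and $-\theta_3=r(v)(R_v+\frac12)\leqslant3\theta_1$. So part (i) holds for large $\|\theta\|$.

For part (ii), note that there are only finitely many dimension vectors $a\leqslant\beta$. So there is $\varepsilon>0$ such that, far out in the sequence, each $a$ with $\vartheta_R(a)\neq0$ satisfies $|\theta(a)|\geqslant\varepsilon\|\theta\|$, with $\theta(a)$ of the same sign as $-\vartheta_R(a)$. Let $M'$ be a step of $M$.

If $M$ is $(-\vartheta_R)$-semistable, then $\theta(M')>0$ forces $\vartheta_R(M')=0$. Lemma \ref{lem:near} gives $\chi(M',M/M')\leqslant0<\theta(M')$.

If not, then $M$ has a submodule $L$ with $\theta(L)\geqslant\varepsilon\|\theta\|$. The Harder--Narasimhan polygon of $M$ is concave, has height zero at both ends, and lies on or above the point $(\dim L,\theta(L))$. Its vertices have integer abscissae, so
\begin{equation}
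\label{equ:concave}
  \theta(M')\geqslant\theta(L)/\dim M .
\end{equation}
For large $\|\theta\|$ this exceeds the bound \eqref{equ:bound}.
\end{proof}

\begin{Remark}
\label{rmk:limits}
Theorem \ref{thm:A} has no exceptions. The exceptions in Theorem \ref{thm:B} come from the two conditions in Theorem \ref{thm:criterion}, which we have only checked when $v$ is large compared with $w$. We make no claim about the other admissible pairs, or about pairs involving a class of positive rank which does not have positive height.
\end{Remark}

\section{Example: Hilbert schemes of points}
\label{sec:example}

This section gives an explicit bound when $w$ is the class of the ideal sheaf of $n$ points. The bound does not depend on the rank of $v$.

\begin{Proposition}
Let $w$ be the class of the ideal sheaf of $n\geqslant2$ points. If $r(v)>0$, $\chi(v\otimes w)=0$, and $\mu(v)\geqslant38n^3$, then $\SD_{v,w}$ is bijective.
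\end{Proposition}

\begin{proof}
Write $\mu=\mu(v)$. We have $\Delta(w)=n>1$ and $\Delta(v)=p(\mu)-n>1$, so the pair is admissible. Setup \ref{set:plane} holds with $k=1$, and
\[
  \beta=(n,2n+1,n),\qquad\theta=r(v)\,(\mu+1-n,\ n,\ -\mu-2-n).
\]
In particular, $\theta_2\neq0$. For a dimension vector $a\leqslant\beta$ we have $-\vartheta_\infty(a)=a_1-a_3$ and
\[
  \big|\theta(a)/r(v)-\mu(a_1-a_3)\big|\leqslant2n^2+n<\mu .
\]
Let $M'$ be a step of a module $M$ of dimension vector $\beta$. If $M$ is $(-\vartheta_\infty)$-semistable, then $\vartheta_\infty(M')=0$ and Lemma \ref{lem:near} applies. Otherwise \eqref{equ:concave} and \eqref{equ:bound} give
\[
  \theta(M')\geqslant\frac{38n^3-2n^2-n}{4n+1}>\tfrac{15}{2}n^2+n+\tfrac14\geqslant\chi(M',M/M').
\]
So Theorem \ref{thm:criterion} applies.
\end{proof}

\end{document}
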